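\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}

\title{Linear chemical distance for level-sets of planar\\ Gaussian free fields on metric graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the order of the chemical distance in level-sets of the metric graph Gaussian free field on a planar box of size $N$. Given that a macroscopic annulus is crossed, its shortest crossing has length of order $N$, with a stretched exponential tail. This removes the factor $(\log N)^{1/4}$ from the bound of Ding and Wirth and answers their question on linearity. The linear bound in fact holds simultaneously for all pairs of points that are connected in the bulk. As a consequence, the closure of each critical Brownian loop soup cluster in a square is connected by rectifiable curves.
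\end{abstract}

\section{Introduction}

\subsection{Gaussian free fields on metric graphs}

The metric graph of $\ZZ^2$ is the union of the unit segments joining neighboring lattice points. A \emph{rectangle} is the part of the metric graph inside a closed axis-parallel rectangle with corners in $\ZZ^2$, and $V_N$ denotes the rectangle $[-N,N]^2$ (with $N$ rounded down). For functions on the metric graph let $\cE(f,g)=\int f'g'$ and $\cE(f)=\cE(f,f)$.

The Gaussian free field $\phi^\Omega$ on a rectangle $\Omega$ is the continuous centered Gaussian field that vanishes on $\partial\Omega$ and has as covariance the Green's function $G^\Omega$ of $\cE$. Equivalently, it is the discrete Gaussian free field with unit conductances, interpolated along the edges by independent Brownian bridges \cite{Lupu}. We write $\phi_N=\phi^{V_N}$. The normalization of \cite{DW} multiplies the field and all lengths by $2$, which affects only constants.

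\subsection{Main results}

For $h\in\mathbb R$, the chemical distance $D_{N,h}(A,A')$ is the length of the shortest path from $A$ to $A'$ inside $\{\phi_N\ge h\}$, and is infinite if there is none. Our first result concerns the crossing of an annulus.

\begin{theorem}\label{thm:annulus}
Fix $h\in\mathbb R$ and $0<\alpha<\beta\le\gamma<1$. There exist $c,C>0$ such that for all large $N$ and all $\lambda\ge1$,
\[
\PP\big(D_{N,h}(V_{\alpha N},\partial V_{\beta N})>\lambda N \,\big|\, D_{N,h}(V_{\alpha N},\partial V_{\gamma N})<\infty\big)\le C\exp(-c\lambda^{1/40}).
\]
\end{theorem}

Every crossing has length at least $(\beta-\alpha)N-1$, so the order $N$ is optimal. Theorem~\ref{thm:annulus} follows from a bound that holds for all pairs of points and at all scales. Diameters are measured in the $\ell_\infty$ norm.

\begin{theorem}\label{thm:uniform}
Fix $h\in\mathbb R$ and $0<\beta<1$. There exists $C>0$ such that for all $N,\lambda\ge1$ the following holds with probability at least $1-Ce^{-\lambda}$. Whenever two distinct vertices $u,v$ are joined in $\{\phi_N\ge h\}\cap V_{\beta N}$ by a path of diameter $\rho$,
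\[
D_{N,h}(u,v)\le C\rho\,\big(\lambda+\log(2N/\rho)\big)^{40}.
\]
In particular, all such pairs satisfy $D_{N,h}(u,v)\le C'\lambda^{40}N$.
\end{theorem}

We have not optimized the exponent $40$. Since the constants do not depend on the mesh, the bound passes to the continuum.

\begin{corollary}\label{cor:soup}
Almost surely, for every cluster of the critical Brownian loop soup in $(-1,1)^2$, any two points of its closure are joined by a rectifiable curve inside that closure. The lengths of these curves can be bounded uniformly over the two points.
\end{corollary}

\subsection{Related work}

Ding and Li \cite{DL} showed for the discrete field that, with positive probability, an annulus has a crossing of length at most $Ne^{(\log N)^a}$, for any $a>1/2$. Ding and Wirth \cite[Theorem 1]{DW} obtained the bound $CN(\log N)^{1/4}$ on the metric graph, with high probability given connectivity, and asked whether the distance is linear. Recently Bi, Gao and Li \cite{BGL} sketched a proof of the same bound for the discrete field. To our knowledge no smaller order was known, even with positive probability. Our results go beyond \cite[Theorem 1]{DW} in three respects.
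\begin{itemize}
\item The logarithmic factor is removed.
\item One may take $\gamma=\beta$, whereas \cite{DW} conditions on the crossing of a strictly larger annulus.
\item The bound has an explicit tail and is uniform over pairs of points.
\end{itemize}
A lattice path in $\{\phi_N\ge h\}$ is also a path in the discrete level-set, so the bound of \cite{DL} improves to $CN$ as well. For two-sided level-sets the behavior is different: crossings have length at least $N^{1+\epsilon}$ \cite{GZ}.

The proof is an induction on scales with two steps. Suppose that at all smaller scales $r$ there is, with probability $1/2$, a circuit of length $Lr$ above level $-K$.

The first step produces, with overwhelming probability, circuits above level $-y$ whose normalized length is $L$ times a polynomial in $K+y$. It uses the exploration martingale and the Cauchy--Schwarz argument of \cite{DW} (see also \cite{LW}). The new point is to run that argument on boxes surrounded by short circuits rather than on single vertices.

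The second step constructs a random curve of linear length near which the field at the $j$-th scale is raised by $j^{3/5}$, more than its fluctuations. Only a stretched exponentially small part of the curve then has to be bypassed by circuits from the first step. This gain beats the polynomial loss and closes the induction. The idea of bending a path slightly at every scale to profit from the noise is taken from the work of Ding and Goswami on Liouville first passage percolation \cite{DG}, and goes back to matching problems \cite{AKT,LS}. We also rely on the loop soup isomorphisms of \cite{Lupu,ALS}.

\subsection{Discussions on future directions}

The following questions are not settled here.
\begin{itemize}
\item Does $N^{-1}D_{N,h}$ converge? A natural candidate for the limit is the intrinsic $\ell_1$-length metric of the continuum clusters.
\item Do the two theorems hold for level-sets of the discrete field? We obtain a linear crossing with positive probability, but not with high probability given a discrete crossing.
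\item What is the true tail in Theorem~\ref{thm:annulus}?
\end{itemize}

\subsection{Notation conventions and organization}

A \emph{box} $B$ of radius $r$ is a lattice translate of $V_r$, and $aB$ is the concentric box of radius $ar$. \emph{Dyadic} means a power of two. A \emph{circuit of $B$} is a simple lattice cycle in $3B\setminus 2B$ that surrounds $2B$. Sums and averages over a box run over its vertices, and $\cE_B$ is the energy restricted to $B$. Almost surely, every interior lattice path in $\{\phi_N\ge h\}$ lies in $\{\phi_N>h\}$, so we work with strict inequalities. The positive constants $c,C$ may change from line to line. In Sections~\ref{sec:expl} and~\ref{sec:circ} they are absolute; in particular they do not depend on $K$ or $L$.

We use four standard facts.
\begin{itemize}
\item[(F1)] Let $B$ have radius $r$ and $4B\subset\Omega\subset V_N$. On $4B$ we have $\phi^\Omega=\phi^{4B}+\varphi$, where $\varphi$ is harmonic and $\phi^{4B}$ is independent of the field outside the interior of $4B$. Moreover $\var\varphi(z)\le C\log(2N/r)$ on $\frac72B$, and $\PP(\osc_{\frac72B}\varphi>y)\le Ce^{-cy^2}$. For $z\in B$ we have $G^{4B}(z,z)=\frac1{2\pi}\log r+O(1)$. The average of $\phi^\Omega$ over any box of radius $r$ in $\Omega$ has variance at most $C\log(2N/r)$. See \cite[Chapters 4 and 6]{LL} and \cite[Section 3]{BDZ}.
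\item[(F2)] If $f$ vanishes on $\partial\Omega$, then $\PP(\phi^\Omega+f\in\mathcal A)\le e^{\cE(f)/2}\,\PP(\phi^\Omega\in\mathcal A)^{1/2}$. This is the Cameron--Martin formula combined with Cauchy--Schwarz.
\item[(F3)] Let $\cI$ be a random compact set with finitely many components such that, for each open $U$, the event $\{\cI\subset U\}$ is determined by the field on $U$. Given $\cI$ and the field on it, the field off $\cI$ is the harmonic extension plus a zero-boundary free field \cite[Proposition 2.1]{ALS}.
\item[(F4)] The components of $\{\phi^\Omega\neq0\}$ have the law of the clusters of the metric graph loop soup of intensity $1/2$ in $\Omega$ \cite{Lupu}. Let $\omega\ge0$ be harmonic, and add an independent Poisson process of boundary excursions with intensity $\frac12\sum_{x,x'\in\partial\Omega}\omega(x)\omega(x')\mu^{x,x'}_\Omega$, where $\mu_\Omega^{x,x'}$ is the excursion measure. Then the clusters containing an excursion have the law of the components of $\{\phi^\Omega+\omega>0\}$ attached to the boundary \cite[Propositions 2.4 and 2.5]{ALS}.
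\end{itemize}

Section~\ref{sec:expl} proves the main inequality for the exploration martingale. Section~\ref{sec:circ} carries out the induction and produces circuits of linear length. Section~\ref{sec:main} deduces the main results.

\section{Exploration martingale}\label{sec:expl}

Fix a dyadic $R\ge16$ and a rectangle $\Omega\subset V_{4R}$. Fix also a source $S\subset\Omega$, which is a box or a lattice segment, and a target box $Q^*\subset\Omega$ disjoint from $S\cup\partial\Omega$. Let $\phi=\phi^\Omega+\omega$, where $\omega\ge0$ is harmonic and vanishes at the vertices of $\partial\Omega\setminus S$.

Let $\cI_0$ be the union of $\partial\Omega$, $S$ and the closures of the components of $\{\phi<0\}$ that meet $S$. Let $A_0$ be the set of vertices of $S$ where $\phi>0$. To obtain $\cI_{t+1}$ from $\cI_t$, follow every edge out of every vertex of $A_t$ up to the first zero of $\phi$, or to its end if there is no zero. Let $A_{t+1}$ be the set of new vertices so reached. Thus $A_t$ consists of the vertices at distance $t$ from $S$ in $\{\phi>0\}$, and $\phi$ vanishes at all boundary points of $\cI_t$ outside $A_t$. The process stops after finitely many steps. Put
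\[
T=\inf\{t:\cI_t\cap Q^*\ne\emptyset\}.
\]
If $T\ge1$, then $T$ is the distance from $S$ to $Q^*$ in $\{\phi>0\}$.

Fact (F3) applies to $\cI_t$. Let $\cF_t$ be the corresponding filtration and $G_t$ the Green's function killed on $\cI_t$. The function $m_t=\E[\phi\mid\cF_t]$ is nonnegative off $\cI_0$. Given a probability measure $\nu$ on the vertices of $Q^*$, define
\[
X=\sum_v\nu(v)\phi(v),\qquad M_t=\E[X\mid\cF_t],\qquad \Sigma_t=\var[X\mid\cF_t],\qquad g_t=G_t\nu .
\]
On $\{T\ge1\}\in\cF_0$ the martingale $M$ is nonnegative. Let $H_t$ be the hitting distribution of $\cI_t$ for metric graph Brownian motion started from $\nu$. Then
\begin{equation}\label{eq:mass}
M_t=\sum_{a\in A_t}H_t(a)\phi(a)\qquad\text{for } t<T.
\end{equation}
For $s\le t$ we have $\cE(g_s,g_t)=\Sigma_t$ and $g_s-g_t=G_sH_t$. Hence
\begin{equation}\label{eq:energy}
\Sigma_s-\Sigma_t=\cE(g_s-g_t)=\sum_{w,w'}H_t(w)G_s(w,w')H_t(w').
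\end{equation}

\begin{lemma}\label{lem:mart}
(a) If $Y$ is a linear combination of values of $\phi$, then
\[
\PP\big(\sup\nolimits_t|\E[Y\mid\cF_t]-\E Y|\ge x\big)\le 2e^{-x^2/(2\var Y)}.
\]
(b) On $\{T\ge1\}$ we have $\PP(\Sigma_s-\Sigma_\infty\ge\delta\mid\cF_s)\le 3M_s/\sqrt\delta$ for all $\delta>0$.
\end{lemma}
\begin{proof}
Part (a) is Doob's inequality for the exponential of the martingale. For (b), note that $\E[e^{-\theta X}\mid\cF_t]=e^{-\theta M_t+\theta^2\Sigma_t/2}$ is a martingale. Since $M_\infty\ge0$, for $\theta>0$ we get
\[
\E\big[1-e^{-\theta^2(\Sigma_s-\Sigma_\infty)/2}\mid\cF_s\big]\le 1-e^{-\theta M_s}\le\theta M_s .
\]
Take $\theta=\delta^{-1/2}$.
\end{proof}

Let $r\Lambda_r(y)$ be the least length of a circuit of $V_r$ on which $\phi^{V_{4r}}>-y$. For integers $K,L\ge1$, our induction hypothesis is
\[
\mathrm H(R):\qquad \PP(\Lambda_r(K)\le L)\ge\tfrac12\quad\text{for all dyadic $r$ with }16\le r<R .
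\]
The following estimate is the key to the paper. It is essential that $\Theta$ is linear in $L$ and polynomial in $y$.

\begin{proposition}\label{prop:key}
Assume $\mathrm H(R)$, and let $y\ge K$ satisfy $\omega\le y$. There is a deterministic integer $\Theta\le Cy^{16}LR$ such that, with probability at least $1-Ce^{-y}$,
\[
\sum_{t=p+1}^{q}M_t\le\Theta\sqrt{\Sigma_p-\Sigma_{q+\Theta}}\qquad\text{for all }0\le p<q<T.
\]
\end{proposition}

The proof uses a random covering. Let $r_k=2^{-k}R$ for $0\le k\le n$, where $r_n=16$. Take nested tilings of the plane by boxes of radius $r_k$, called boxes of level $k$. Using a half-open convention, assign to each vertex $z$ the boxes $B_0(z)\supset\dots\supset B_n(z)$ containing it.

A box $B$ is \emph{admissible} if $4B\subset\Omega\setminus(\partial\Omega\cup S\cup Q^*)$. A box of level $k\ge1$ is \emph{good} if it is admissible and has a circuit of length at most $Lr_k$ on which $\phi$ does not vanish. For a vertex $z\in\Omega\setminus(S\cup Q^*)$, let $k(z)$ be the first $k$ for which $B_k(z)$ is good, with $k(z)=n+1$ if there is none. Put
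\[
\cB_k=\{B_k(z):k(z)=k\}\quad(1\le k\le n),\qquad \cB_{n+1}=\{z:k(z)=n+1\}.
\]
Let $\bar m_t(B)$ be the average of $m_t$ over $2B$, and let $d_z$ be the minimum of $1$ and the distance from $z$ to the zero set of $\phi$. The next two lemmas are proved at the end of the section.

\begin{lemma}\label{lem:cover}
Under the assumptions of Proposition~\ref{prop:key}, the following hold with probability at least $1-Ce^{-y}$:
\begin{itemize}
\item[(i)] $\sum_{k=1}^{n+1}(y+k)2^{-k}|\cB_k|^{1/2}\le Cy^{16}$;
\item[(ii)] $\bar m_t(B)\le C(y+k)$ for all $t$, all $k\le n$ and all $B\in\cB_k$;
\item[(iii)] $\phi(z)^2\le C(y+n)^2d_z$ for all interior vertices $z$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:box}
Let $B$ be a good box and suppose that $A_t\cap B\neq\emptyset$ for some $t<T$. Then
\[
\mu_t(B):=\sum_{a\in A_t\cap B}H_t(a)\phi(a)\le C\,\bar m_t(B)\,\cE_{2B}(g_t)^{1/2}.
\]
\end{lemma}

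\begin{proof}[Proof of Proposition~\ref{prop:key}]
We work on the event of Lemma~\ref{lem:cover} and split the sum \eqref{eq:mass} according to $k(a)$.

Let $k\le n$ and $B\in\cB_k$, and fix a circuit that makes $B$ good. Let $s_B$ be the first time $s$ at which $A_s$ meets this circuit. If $A_t$ meets $B$, then $s_B\le t$ and the circuit is positive. It is then completely explored by time $s_B+Lr_k$, and from that time on $g$ vanishes on $2B$, since $\nu$ lives outside the circuit. This has two consequences.

First, $\mu_t(B)\neq0$ for at most $Lr_k$ values of $t<T$. Second, $g_t=g_t-g_{t+Lr_k}$ on $2B$ whenever $A_t$ meets $B$. The boxes $2B$ have bounded overlap, so \eqref{eq:energy} gives
\[
\sum_{t=p+1}^q\ \sum_{B\in\cB_k:\,A_t\cap B\ne\emptyset}\cE_{2B}(g_t)\le C\sum_{t=p+1}^q(\Sigma_t-\Sigma_{t+Lr_k})\le CLr_k(\Sigma_p-\Sigma_{q+LR}).
\]
By Lemma~\ref{lem:box}, (ii) and Cauchy--Schwarz over the pairs $(t,B)$,
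\[
\sum_{t=p+1}^q\sum_{B\in\cB_k}\mu_t(B)\le C(y+k)\,Lr_k\,|\cB_k|^{1/2}\sqrt{\Sigma_p-\Sigma_{q+LR}} .
\]

It remains to treat the vertices of $\cB_{n+1}$. A vertex $a\in A_t$ with $t\ge1$ is at distance at least $d_a$ from $\cI_{t-1}$, so $G_{t-1}(a,a)\ge d_a/4$. By \eqref{eq:energy},
\[
\sum_{a\in A_t}H_t(a)^2d_a\le4(\Sigma_{t-1}-\Sigma_t).
\]
Each vertex belongs to at most one $A_t$. By (iii) and Cauchy--Schwarz, these vertices therefore contribute at most $C(y+n)|\cB_{n+1}|^{1/2}\sqrt{\Sigma_p-\Sigma_q}$. Summing over $k$ and using (i) completes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cover}}

We always have $|\cB_k|\le C4^k$. We claim that
\begin{equation}\label{eq:count}
\E|\cB_k|\le C4^k\exp(-ck^{1/4})\qquad\text{for }y^8\le k\le n+1.
\end{equation}
By Markov's inequality, \eqref{eq:count} implies that $|\cB_k|\le4^kk^{-6}$ for all $k\ge y^8$, outside an event of probability $Ce^{-cy^2}$. This gives (i).

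To prove \eqref{eq:count} we may assume that $k$ is large. Put $k_0=\lceil k/2\rceil$. At most $C2^{k_0}$ boxes of level $k_0$ meet $\Omega\setminus(S\cup Q^*)$ without being admissible, and they contribute at most $C4^k2^{-k/2}$. So fix $z$ such that $B_{k_0}(z)$, and hence each later $B_j=B_j(z)$, is admissible. It suffices to bound the probability that no $B_j$ with $k_0\le j<k$ is good.

Let $\mathcal G_j$ be generated by $\phi$ outside the interior of $4B_j$, and let $\varphi_j$ be the harmonic extension of $\phi$ into $4B_j$. Put $x=k^{1/8}\ge y\ge K$. Call $j$ a \emph{success} if $B_j$ is good or $\osc_{3B_j}\varphi_j>2x$. This event is in $\mathcal G_{j+2}$, because $4B_{j+2}\subset2B_j$.

On $\{|\varphi_j(z)|\ge3x\}$ a success has conditional probability at least $1/2$ given $\mathcal G_j$. Indeed, either the oscillation exceeds $2x$, or $\varphi_j$ has constant sign and modulus at least $K$ on $3B_j$, in which case $\mathrm H(R)$ applies to $\pm\phi^{4B_j}$.

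By (F1), $\varphi_{j+m}(z)-\varphi_j(z)$ is a Gaussian variable independent of $\mathcal G_j$, with variance at least $cm-C$. For $m=\lceil Cx^2\rceil$ we thus have $\PP(|\varphi_{j+m}(z)|\ge3x\mid\mathcal G_j)\ge1/2$. So each run of $m+2$ levels contains a success with conditional probability at least $1/4$, and the probability of no success is at most $Ce^{-ck/x^2}$. Since $\osc\omega\le x$, (F1) also shows that some oscillation exceeds $2x$ with probability at most $Cke^{-cx^2}$. This proves \eqref{eq:count}.

For (ii), the average of $\phi$ over $2B$ has mean at most $y$ and variance at most $Ck$. Apply Lemma~\ref{lem:mart}(a) and a union bound over the at most $C4^k$ admissible boxes of level $k$.

For (iii), put $x=C(y+n)$ with $C$ large. With probability at least $1-Ce^{-y}$ we have $|\phi|\le x$ at all vertices. Condition on such vertex values. A zero within distance $\phi(z)^2/(100x^2)$ of $z$ forces one of the adjacent bridges to deviate from its mean by $|\phi(z)|/2$ within that distance. This has probability at most $Ce^{-cx^2}$, and a union bound over the $C4^n$ vertices finishes the proof. \qed

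\subsection{Proof of Lemma~\ref{lem:box}}

Let $r$ be the radius of $B$. As noted above, $B$ has a positive circuit. Hence $\cI_0$ does not meet $2B$, and $m_t\ge0$ on $2B$.

Let $f$ be harmonic off $\cI_t$, equal to $\phi$ on $A_t\cap B$ and to $0$ on the rest of $\cI_t$. Then $\mu_t(B)=\sum_v\nu(v)f(v)$, and $0\le f\le m_t$ on $2B$ by the maximum principle. The restriction of $f$ to $\ZZ^2$ is subharmonic at the vertices of $2B$ at distance at least $2$ from $B$. The mean value inequality on boxes of radius $r/8$ gives $f\le C\bar m_t(B)$ at the vertices of $\partial(\frac54B)$. Therefore
\[
\mu_t(B)\le C\bar m_t(B)\,\pi,
\]
where $\pi$ is the probability that Brownian motion from $\nu$ hits $\frac54B$ before $\cI_t$.

Let $B'$ be a concentric box with radius between $\frac32r$ and $\frac74r$. We decompose according to the last vertex $w\in\partial B'$ visited before hitting $\frac54B$. The expected number of steps from $w$ to its inner neighbor, before hitting $\cI_t$, is at most $g_t(w)$. From that neighbor, $\frac54B$ is hit before $\partial B'$ with probability at most $C/r$, by gambler's ruin. So $\pi\le Cr^{-1}\sum_{w\in\partial B'}g_t(w)$. Averaging over $B'$ gives
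\[
\pi\le Cr^{-2}\sum_{w\in2B}g_t(w).
\]

Finally, $g_t$ vanishes on a lattice path from $\partial(2B)$ to $B$, which meets at least $r$ rows or at least $r$ columns of $2B$. Applying the one-dimensional Poincar\'e inequality along these lines, and then in the transverse direction, we get $r^{-2}\sum_{2B}g_t^2\le C\cE_{2B}(g_t)$. The lemma follows by Cauchy--Schwarz. \qed

\section{Circuits of linear length}\label{sec:circ}

The goal of this section is the following result.

\begin{proposition}\label{prop:circuits}
There are absolute constants $K,L$ such that $\mathrm H(R)$ holds for every dyadic $R$.
\end{proposition}

We first state the two lemmas on which the induction rests, and prove them in the subsections below. The first improves the probability in $\mathrm H(R)$ at a polynomial cost in length.

\begin{lemma}\label{lem:boost}
Assume $\mathrm H(R)$. For all dyadic $16\le r\le R$ and all $y\ge1$,
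\[
\PP\big(\Lambda_r(y)>C(K+y)^{16}L\big)\le Ce^{-cy}.
\]
\end{lemma}

The second provides a short curve along which the field is high. Let $K$ exceed a large absolute constant and let $R>K^2$ be dyadic. Put $t_j=K+j$, and let $\theta_j$ be the largest power of $1/2$ that is at most $t_j^{-2/3}$. Define
\[
\ell_0=\theta_0^2R,\qquad \ell_{j+1}=\theta_j^3\ell_j,\qquad w_j=\theta_j\ell_j,\qquad \rho_j=\ell_j/\theta_j .
\]
Let $J$ be the last index with $\ell_J\ge16$. For $j\le J$, let $\cD_j$ be the partition of $[-3R,3R]$ into intervals of length $\ell_j$. These intervals form a forest under inclusion.

\begin{lemma}\label{lem:plant}
One can couple two copies $\phi,\phi'$ of $\phi^{V_{4R}}$, a lattice path $\Gamma$ from $\{-3R\}\times\mathbb R$ to $\{3R\}\times\mathbb R$, and boxes $B_I$ of radius $\rho_j$ for $I\in\cD_j$, $j\le J$, so that the following hold.
\begin{itemize}
\item[(a)] The path and the boxes are independent of $\phi'$, and $\E|\Gamma|\le CR$.
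\item[(b)] $\Gamma$ is the concatenation of pieces $\Gamma_{I'}$, $I'\in\cD_J$, with $\Gamma_{I'}\subset B_I$ whenever $I'\subset I$. Each $4B_I$ lies in $(-4R,4R)\times(2R,3R)$.
\item[(c)] If $I$ is chosen uniformly from $\cD_j$, independently of everything else, then
\[
\PP\big(\min\nolimits_{3B_I}(\phi-\phi')<t_j^{3/5}-K\big)\le C\exp(-ct_j^{1/15}).
\]
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:circuits}]
We take $K$ and $L$ to be large absolute constants and show that $\mathrm H(R)$ implies $\PP(\Lambda_R(K)\le L)\ge1/2$. Since $\mathrm H(16)$ is vacuous, this suffices.

If $R\le K^2$, then $\phi^{V_{4R}}>-K$ everywhere with probability at least $1-CK^4e^{-cK^2/\log K}\ge1/2$, and in that case $\Lambda_R(K)\le24$. So let $R>K^2$ and take the coupling of Lemma~\ref{lem:plant}.

For $j<J$, call $I\in\cD_j$ \emph{protected} if $B_I$ has a circuit of length at most $t_j^{17}L\ell_j$ on which $\phi>-K$. Call $I\in\cD_J$ protected if $\phi>-K$ on all of $B_I$. Let $q_j$ be the probability that a uniformly chosen $I\in\cD_j$ is not protected. We claim that
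\begin{equation}\label{eq:qj}
q_j\le C\exp(-ct_j^{1/15}).
\end{equation}
By (c) we may assume that $\phi\ge\phi'+t_j^{3/5}-K$ on $3B_I$. By (a) we may treat $B_I$ as deterministic when estimating $\phi'$. Note that $\log(8R/\rho_j)\le Ct_j\log t_j$.

Suppose $j<J$. By (F1), the harmonic part of $\phi'$ in $4B_I$ is at least $-t_j^{3/5}/2$ on $3B_I$, except with probability $C\exp(-ct_j^{1/5}/\log t_j)$. Apply Lemma~\ref{lem:boost} to the zero-boundary part with $y=t_j^{3/5}/2$. Since $C(K+y)^{16}\rho_j\le t_j^{17}\ell_j$, this gives \eqref{eq:qj}.

Suppose $j=J$. Then $\rho_J\le Ct_J^3$, and $\phi'$ has variance at most $C\log R\le Ct_J\log t_J$. A union bound over the edges of $B_I$ shows that $\phi'>-t_J^{3/5}$ there, except with probability $Ct_J^6\exp(-ct_J^{1/5}/\log t_J)$. This proves \eqref{eq:qj}.

As $|\cD_0|\le CK^{4/3}$, all intervals of $\cD_0$ are protected with probability at least $0.99$. For each protected interval that has an unprotected child, select one circuit as in the definition. The expected total length of the selected circuits is at most
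\[
\sum_{j<J}|\cD_{j+1}|\,q_{j+1}\,t_j^{17}L\ell_j=6LR\sum_{j<J}\theta_j^{-3}t_j^{17}q_{j+1}\le\frac{LR}{1000},
\]
provided $K$ is large; this choice of $K$ does not depend on $L$. Also $\E|\Gamma|\le LR/1000$ for $L$ large. Hence, with probability at least $7/8$, all of $\cD_0$ is protected and $\Gamma$ and the selected circuits have total length at most $LR/4$.

On this event every unprotected $I'\in\cD_J$ has a protected ancestor with an unprotected child, so $\Gamma_{I'}$ is enclosed by a selected circuit. Keep only the circuits whose enclosed regions are maximal under inclusion. If two such regions meet, then so do their circuits. These circuits, together with the parts of $\Gamma$ not enclosed by any of them, therefore form a connected subset of $\{\phi>-K\}$. It contains a left-right crossing of $[-3R,3R]\times(2R,3R)$ of length at most $LR/4$.

By symmetry and a union bound, this rectangle and its three rotations about the origin all have such crossings with probability at least $1/2$. The union of the four crossings contains a circuit of $V_R$ of length at most $LR$.
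\end{proof}

\subsection{Proof of Lemma~\ref{lem:boost}}

We run the exploration of Section~\ref{sec:expl} at scale $r$ in $\Omega=[-4r,4r]\times[2r,3r]$. Let $S$ be the left side of $\Omega$ without its corners, and let $\omega=y$ on $S$. Let $\nu$ be uniform on the box $Q^*$ with center $(7r/2,5r/2)$ and radius $r/4$. Then $T\ge1$, $M_0=\E X\ge cy$ and $\Sigma_0=\var X\le C$.

By Lemma~\ref{lem:mart}(a), $M_t\ge M_0/2$ for all $t$, except with probability $Ce^{-cy^2}$. Apply Proposition~\ref{prop:key} with $K+y$ in place of $y$, and with $p=0$. It gives $cq\le C\Theta$ for every $q<T$. Thus $T\le C(K+y)^{16}Lr$ with probability at least $1-Ce^{-cy}$.

The loops in $\Omega$ and the excursions from $S$ to $S$ in $\Omega$ are among the loops and boundary excursions of $V_{4r}$. By (F4), the positive cluster of $S$ can therefore be coupled to lie inside $\{\phi^{V_{4r}}+y>0\}$. So, with the probability above, this set contains a left-right crossing of $[-3r,3r]\times(2r,3r)$ of length at most $C(K+y)^{16}Lr$. Four rotated crossings yield the required circuit. \qed

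\subsection{Proof of Lemma~\ref{lem:plant}}

\emph{The curve.} Let $\phi'$ be a free field and let $\epsilon_I$, for $I\in\cD_j$ and $j<J$, be independent uniform signs, independent of $\phi'$. For $I\in\cD_j$, let $\tau_I$ be the continuous function that vanishes off $I$, equals $2w_j$ on the middle half of $I$, and is linear on the two outer quarters. Put
\[
f_0\equiv 5R/2,\qquad f_{j+1}=f_j+\sum_{I\in\cD_j}\epsilon_I\tau_I .
\]
Then $f_j$ is linear on each $I\in\cD_j$, with a slope that we denote by $s_I$, and
\begin{equation}\label{eq:f}
|f_j'|\le8\sum_{i<j}\theta_i\le Ct_j^{1/3},\qquad |f_{j'}-f_j|\le3w_j\quad(j'\ge j).
\end{equation}
At each point the slope of $f_j$ is a sum of independent signs with coefficients at most $8\theta_i$, and $\sum_i\theta_i^2\le C$.

Let $\Gamma$ join the points $(x,\lfloor f_J(x)\rfloor)$, $x\in\ZZ\cap[-3R,3R]$, by one horizontal step followed by vertical steps. Then $\E|\Gamma|\le12R+\E\int|f_J'|\le CR$. Center $B_I$ at $(x_I,\lfloor f_J(x_I)\rfloor)$, where $x_I$ is the midpoint of $I$. Now (a) is clear, and (b) follows from \eqref{eq:f}, since $\rho_j\ge t_j^{2/3}\ell_j$ and $\rho_0=\theta_0R$.

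\emph{An orthonormal family.} Let $a_I$ be the continuous function that vanishes off the middle half of $I$, equals $1$ on the middle quarter, and is linear in between. Let $b$ be the odd continuous function that equals $1$ on $[1,3]$, vanishes on $[4,\infty)$, and is linear on $[0,1]$ and $[3,4]$. For $I\in\cD_j$ with $j<J$, define
\[
\chi_I(x,z)=a_I(x)\,b\Big(\frac{z-f_j(x)}{w_j}\Big)\qquad\text{for }(x,z)\in\ZZ^2,
\]
and interpolate linearly on edges. The support has at most $C\ell_jw_j$ vertices, and the increments are at most $C(1+|s_I|)/w_j$. In each of $\ell_j/4$ columns, $\chi_I$ changes by $2$ over at most $4w_j$ steps. Hence
\begin{equation}\label{eq:chi}
c/\theta_j\le\cE(\chi_I)\le C(1+|s_I|)^2/\theta_j .
\end{equation}
Put $e_I=\chi_I/\cE(\chi_I)^{1/2}$. Then $|e_I|\le1/2$, and $e_I$ depends only on the signs of stages before $j$.

Consider the band $\mathcal T_j=\{(x,z):|z-f_{j+1}(x)|\le w_j\}$. By construction,
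\begin{equation}\label{eq:band}
\chi_I(x,z)=\epsilon_Ia_I(x)\qquad\text{at the vertices of }\mathcal T_j,\text{ for }I\in\cD_j .
\end{equation}
Let $I'\in\cD_{j'}$ with $j'>j$. The support of $\chi_{I'}$ is within vertical distance $7w_{j+1}$ of the graph of $f_{j+1}$. Since $w_{j+1}\le\theta_j^3w_j$ and $w_j\ge t_j^{4/3}$, this support and its lattice neighbors lie in $\mathcal T_j\cap(I'\times\mathbb R)$. As $a_I$ is linear on $I'$, \eqref{eq:band} shows that $\chi_I$ is harmonic on the support of $\chi_{I'}$. Therefore $\cE(\chi_I,\chi_{I'})=0$. Distinct functions of the same stage have separated supports. So for every choice of signs, the $e_I$ are orthonormal for $\cE$.

\emph{The coupling.} Given the signs, the variables $\xi_I=\cE(\phi',e_I)$ are independent standard Gaussians. Define
\[
\eta_I=2|\xi_I|\,\mathbf 1\{-1\le\epsilon_I\xi_I<0\},\qquad \phi=\phi'+\sum_I\eta_I\epsilon_Ie_I .
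\]
In words, we flip the coefficient $\xi_I$ when it has modulus at most $1$ and its sign disagrees with $\epsilon_I$. Given the signs, the law of $\phi$ has density
\[
\prod_I q\big(\epsilon_I\,\cE(\phi,e_I)\big),\qquad q(x)=1+\operatorname{sgn}(x)\mathbf 1\{|x|\le1\},
\]
with respect to the law of the free field. We have $q(x)+q(-x)=2$, and $e_I$ depends only on earlier stages. Averaging over the signs, from the last stage to the first, therefore gives the constant $1$. Thus $\phi$ is a free field.

\emph{Proof of (c).} Let
\[
\psi_i(x)=\sum_{I\in\cD_i}\eta_I\,a_I(x)\,\cE(\chi_I)^{-1/2}.
\]
This function is nonnegative and $8/\ell_i$-Lipschitz. Consider a vertex $(x,z)$, and let $i^*$ be the first stage whose band does not contain it, if there is one. By \eqref{eq:band}, each stage $i<i^*$ contributes $\psi_i(x)$ to $\phi-\phi'$. Stage $i^*$ contributes at least $-1$. Later stages contribute nothing, because their supports lie in $\mathcal T_{i^*}$.

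Let $I\in\cD_j$ and $i<j$. We have $\rho_j\le\rho_{i+1}\le2\theta_iw_i$. By \eqref{eq:f}, every point of $3B_I$ satisfies
\[
|z-f_{i+1}(x)|\le3w_{i+1}+Ct_i^{1/3}\rho_{i+1}\le w_i ,
\]
so $3B_I\subset\mathcal T_i$. Moreover $\sum_{i<j}24\rho_j/\ell_i\le1$. Since $\phi-\phi'$ is linear on edges, it follows that
\begin{equation}\label{eq:gain}
\min_{3B_I}(\phi-\phi')\ge\sum_{i<j}\psi_i(x_I)-2 .
\end{equation}
If $j\le K$, then $-2\ge t_j^{3/5}-K$ and there is nothing more to prove.

Let $j>K$, let $I$ be uniform in $\cD_j$, and let $I_i\in\cD_i$ be its ancestors. The events that $I$ lies in the middle quarter of $I_i$ are independent and have probability $1/4$. Given $I$ and the signs, the $\eta_{I_i}$ are i.i.d.\ with $\PP(\eta_{I_i}\ge1)\ge c$. So, except with probability $Ce^{-cj}$, at least $cj$ indices $i<j$ satisfy both $a_{I_i}(x_I)=1$ and $\eta_{I_i}\ge1$. By Hoeffding's inequality, $|s_{I_i}|\le j^{1/30}$ for all $i<j$, except with probability $2j\exp(-cj^{1/15})$. Outside these exceptional events, \eqref{eq:chi} gives
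\[
\sum_{i<j}\psi_i(x_I)\ge cj\cdot j^{-1/3}\cdot j^{-1/30}=cj^{19/30}\ge t_j^{3/5}.
\]
Together with \eqref{eq:gain}, this proves (c). \qed

\section{Chemical distance in two dimensions}\label{sec:main}

From now on $K$ and $L$ are the constants of Proposition~\ref{prop:circuits}, so Proposition~\ref{prop:key} and Lemma~\ref{lem:boost} hold at every scale. Constants may now depend on $h,\alpha,\beta,\gamma$.

Let $s_*$ be a large absolute constant. For dyadic $s\ge s_*$, let $\cQ_s$ be the family of boxes of radius $s$ with centers in $8s\ZZ^2$. The boxes $3Q$, $Q\in\cQ_s$, are disjoint. We say that a connected set \emph{carries} $Q$ if it meets $Q$ and contains a circuit of $Q$. Two remarks will be used repeatedly.
\begin{itemize}
\item Two connected sets that carry the same box share a vertex. Indeed, their circuits either meet or are nested, and in the latter case the set with the outer circuit crosses the inner one.
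\item For distinct $Q_1,Q_2\in\cQ_s$, a path from $Q_1$ to $2Q_2$ meets every circuit of $Q_1$ and every circuit of $Q_2$.
\end{itemize}
We derive the main results from the next lemma, whose proof is postponed.

\begin{lemma}\label{lem:local}
Let $r$ and $s\ge s_*$ be dyadic, with $\kappa=r/s\ge C\log^2(2N/r)$. Let $B$ be a box of radius $r$ centered in $\frac r2\ZZ^2$, with $4B\subset V_N$. With probability at least $1-Ce^{-c\sqrt\kappa}$, every connected set $\cC\subset\{\phi_N>h\}\cap B$ has the following properties.
\begin{itemize}
\item[(i)] If $\cC$ has diameter at least $r/2$, then it is contained in a connected subset of $\{\phi_N>h\}\cap3B$ that carries a box of $\cQ_s$.
\item[(ii)] If $\cC$ carries distinct $Q_1,Q_2\in\cQ_s$, then $D_{N,h}(Q_1,2Q_2)\le\kappa^{18}r$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Let $r_0$ be the largest power of two not exceeding $(1-\beta)N/100$. For a large constant $A$, let $\kappa_j$ be the smallest power of two that is at least $A(\lambda+j)^2$. Put
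\[
r_j=4^{-j}r_0,\qquad r_j'=r_j/64,\qquad s_j=r_j'/\kappa_j,\qquad W_j=V_{\beta N+r_0-r_j}.
\]
For each $j$ with $s_j\ge s_*$, apply Lemma~\ref{lem:local} with $s=s_j$ to all boxes of radius $r\in\{r_j,r_j'\}$ that are centered in $\frac r2\ZZ^2$ and meet $V_{\beta N+r_0}$. There are at most $C16^j$ of them. If $A$ is large, all the conclusions hold simultaneously with probability at least $1-Ce^{-\lambda}$, and we work on this event. Note that a set of diameter at most $r$ that meets $V_{\beta N+r_0}$ lies in one of these boxes of radius $r$.

Let $\mathsf D_j$ be the maximum of $D_{N,h}(u,v)$ over the endpoints of lattice paths in $\{\phi_N>h\}\cap W_j$ of diameter at most $r_j/2$. We claim that
\begin{equation}\label{eq:rec}
\mathsf D_j\le2\mathsf D_{j+1}+C(\lambda+j)^{36}r_j .
\end{equation}
If $s_j<s_*$, then $r_j\le C\kappa_j$ and the trivial bound $\mathsf D_j\le Cr_j^2$ suffices. Otherwise let $P$ be such a path from $u$ to $v$. We may assume that its diameter exceeds $r_{j+1}/2$.

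Apply (i) to an initial and a terminal piece of $P$, each of diameter $r_j'/2$. We obtain connected sets $\cC_1\ni u$ and $\cC_2\ni v$ in $\{\phi_N>h\}\cap W_{j+1}$, of diameter at most $6r_j'\le r_{j+1}/2$, which carry boxes $Q_1,Q_2\in\cQ_{s_j}$. If $Q_1=Q_2$, these two sets share a vertex. If not, $\cC_1\cup P\cup\cC_2$ has diameter at most $r_j$ and carries both boxes. Then (ii) gives a path of length at most $(64\kappa_j)^{18}r_j$ that meets both $\cC_1$ and $\cC_2$. In either case \eqref{eq:rec} follows.

Since $\mathsf D_j=0$ for large $j$, iterating \eqref{eq:rec} gives $\mathsf D_j\le C(\lambda+j)^{36}r_j$. This proves the theorem for paths of diameter $\rho\le r_0/2$.

Now let $P\subset V_{\beta N}$ have larger diameter. If $s_0<s_*$, then $N\le C\lambda^2$ and the trivial bound $CN^2$ suffices. Otherwise each edge of $P$ lies in a subpath of diameter $r_0'/2$. By (i), it therefore lies in a connected subset of $\{\phi_N>h\}\cap W_1$ of diameter at most $r_1/2$ that carries a box of $\cQ_{s_0}$. Take a shortest chain of such sets from $u$ to $v$ in which consecutive sets share a vertex. No box is carried by three members of the chain, so the chain has at most $C(N/s_0)^2\le C\lambda^4$ members. Hence $D_{N,h}(u,v)\le C\lambda^4\mathsf D_1\le C\lambda^{40}N$.
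\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:annulus}]
On the conditioning event, a vertex of $V_{\alpha N}$ is joined to a vertex of $\partial V_{\beta N}$ within $\{\phi_N\ge h\}\cap V_{\beta N}$. This event has probability bounded below uniformly in $N$, by \cite[Section 4]{DW} (following \cite[Proposition 4]{DL}). Apply Theorem~\ref{thm:uniform} with $c\lambda^{1/40}$ in place of $\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:soup}]
Let $\mathsf C_k$ be the closure of the $k$-th largest cluster. It is a compact subset of the open square \cite{SW}. By \cite[Theorems 2 and 3]{ALS2}, there is a coupling in which, along a subsequence, the $k$-th largest sign cluster of $\phi_N$ scaled by $1/N$ converges almost surely to $\mathsf C_k$ in the Hausdorff metric, for every $k$.

For rational $\beta<1$, let $NZ_{N,\beta}$ be the largest intrinsic diameter of a sign cluster contained in $V_{\beta N}$. Theorem~\ref{thm:uniform}, applied to $\pm\phi_N$ with $h=0$, gives $\sup_N\E Z_{N,\beta}<\infty$. By Fatou's lemma, $\liminf Z_{N,\beta}<\infty$ almost surely along the subsequence. Choose $\beta$ with $\mathsf C_k\subset(-\beta,\beta)^2$, approximate two points of $\mathsf C_k$ by points of the sign clusters, and apply the Arzel\`a--Ascoli theorem to the shortest paths between them.
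\end{proof}

\subsection{Proof of Lemma~\ref{lem:local}}

We reduce the lemma to a statement about the zero-boundary field. Given a continuous function $\psi$ on $V_{3r}$, call a component $\cC$ of $\{\psi>0\}$ \emph{bad} if it lies in the interior of $V_{3r}$ and one of the following holds:
\begin{itemize}
\item[(B1)] $\cC$ has diameter at least $r/2$ and carries no box of $\cQ_s$;
\item[(B2)] $\cC$ carries distinct $Q_1,Q_2\in\cQ_s$, but contains no path of length at most $\kappa^{18}r$ from $Q_1$ to $2Q_2$.
\end{itemize}

\begin{lemma}\label{lem:bad}
For dyadic $r\ge s\ge s_*$ and $\kappa=r/s$, the field $\phi^{V_{4r}}$ has a bad component with probability at most $Ce^{-c\kappa}$.
\end{lemma}

Assume this for now. The center of $B$ lies in $8s\ZZ^2$, so we may use it as the origin in the definition of a bad component. Let $y=c_1\sqrt\kappa$ with $c_1$ small. Let $\chi:4B\to[0,1]$ be a $C/r$-Lipschitz function that vanishes on $B$ and equals $1$ outside $2B$. Put
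\[
\psi=\phi_N-h-y\chi=\phi^{4B}+(\varphi-h-y\chi).
\]
By (F1) and the lower bound on $\kappa$, we have $|\varphi-h|\le y/2$ on $\frac72B$, except with probability $Ce^{-cy}$. Condition on such a $\varphi$.

By Lemma~\ref{lem:boost} applied to $-\phi^{4B}$, there is a circuit of $B$ on which $\psi<0$, except with probability $Ce^{-cy}$. In that case every component of $\{\psi>0\}$ that meets $B$ lies in the interior of $3B$.

By the gradient estimate for harmonic functions, $\varphi-h-y\chi$ agrees on $3B$ with a function that vanishes on $\partial(4B)$ and has energy at most $Cy^2$. By (F2) and Lemma~\ref{lem:bad}, $\psi$ has a bad component with probability at most $Ce^{Cy^2-c\kappa}$, which is at most $Ce^{-c\kappa/2}$ for small $c_1$.

Finally, $\psi=\phi_N-h$ on $B$ and $\psi\le\phi_N-h$ on $3B$. So (i) and (ii) follow by considering the component of $\{\psi>0\}$ that contains $\cC$. \qed

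\subsection{Proof of Lemma~\ref{lem:bad}}

We may assume that $\kappa$ is large. Write $\phi=\phi^{V_{4r}}$.

\emph{Components of type (B1).} By (F4), we may realize the sign clusters as clusters of a loop soup. Call a loop \emph{special for} $Q\in\cQ_s$ if it lies in $10Q$, meets $Q$, and its range contains a circuit of $Q$ and a circuit of $3Q$. If $10Q$ lies in the interior of $V_{4r}$, such loops have total intensity at least $c$. Indeed, the Brownian loop measure charges every uniform neighborhood of a given loop, the random walk loop measure converges to it \cite{LT}, and $s\ge s_*$.

Let $\mathcal L'$ be the collection of loops that are not special for any box. A cluster containing a special loop carries a box. So a component of type (B1) is a cluster of $\mathcal L'$ that meets no special loop.

Condition on $\mathcal L'$, and consider one of its clusters in $V_{3r}$ of diameter at least $r/2$. It meets $4Q$ for at least $c\kappa$ boxes $Q\in\cQ_s$ with disjoint $10Q$, and it meets every loop that is special for one of them. Hence it avoids all special loops with conditional probability at most $e^{-c\kappa}$.

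It remains to show that the expected number of such clusters is bounded. Each of them crosses $3B\setminus\frac12B$ for one of a bounded number of boxes $B$ of radius $r/16$. By Lemma~\ref{lem:boost} and (F1), there is a constant $y$ such that, with probability at least $1/2$, we have $\phi>-y$ on a circuit of $B$ and $\phi<y$ on a circuit of $\frac14B$. Apply (F2) with a function of bounded energy that equals $y$ on $3B\setminus2B$ and $-y$ on $\frac34B$. It shows that with probability at least $c$ there are circuits of both signs, in which case no sign cluster crosses $3B\setminus\frac12B$.

Now reveal the $\mathcal L'$-clusters of the vertices of $\partial(\frac12B)$ one at a time. At each step the loops avoiding the revealed clusters form a Poisson process dominated by the full soup. So, after each crossing cluster is found, the conditional probability of finding another is at most $1-c$. The number of crossing clusters is therefore dominated by a geometric variable, as required.

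\emph{Components of type (B2).} There are at most $C\kappa^4$ relevant pairs $(Q_1,Q_2)$, so it suffices to treat one. Run the exploration of Section~\ref{sec:expl} with
\[
R=r,\qquad \Omega=V_{4r},\qquad \omega=0,\qquad S=Q_1,\qquad Q^*=2Q_2,
\]
and with $\nu$ uniform on $Q_2$. Let $\Theta\le C\kappa^{16}r$ be given by Proposition~\ref{prop:key} with $y=\kappa$. Put $\tau_j=1600j\Theta$, so that $\tau_\kappa\le\kappa^{18}r$.

Suppose there is a component of type (B2) for this pair. Its circuit around $2Q_2$ keeps $\cI_0$ away from $Q^*$, so $T\ge1$. Every positive path from $Q_1$ to $2Q_2$ belongs to the component, so $T>\tau_\kappa$. Consequently $g_{\tau_\kappa}\ge G^{2Q_2}\nu\ge c$ on $\frac32Q_2$. On the other hand, the exploration eventually reaches $Q_2$, so $g_\infty$ vanishes on a lattice path in $\frac32Q_2$ of diameter at least $s/2$. This path meets $s/2$ rows or columns, each of which contributes at least $c/r$ to $\cE(g_{\tau_\kappa}-g_\infty)$. By \eqref{eq:energy},
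\begin{equation}\label{eq:left}
\Sigma_{\tau_\kappa}-\Sigma_\infty\ge c/\kappa .
\end{equation}
Furthermore, on the event of Proposition~\ref{prop:key}, the inequality $T>\tau_\kappa$ implies that for every $j<\kappa$ the event
\[
E_j=\Big\{\min_{\tau_j<t\le\tau_j+800\Theta}M_t\le\tfrac1{800}\sqrt{\Sigma_{\tau_j}-\Sigma_{\tau_{j+1}}}\Big\}\in\cF_{\tau_{j+1}}
\]
occurs. We claim that on $\{T\ge1\}$,
\begin{equation}\label{eq:contract}
\E\big[M_{\tau_{j+1}}^{1/2}\mathbf 1_{E_j}\mid\cF_{\tau_j}\big]\le\tfrac12M_{\tau_j}^{1/2}.
\end{equation}
Write $m=M_{\tau_j}$; we may assume $m>0$. The event that $M$ drops to $m/16$ or below during $(\tau_j,\tau_{j+1}]$ contributes at most $\sqrt m/4$, by optional stopping and Jensen's inequality. If this does not happen, then $E_j$ forces $\Sigma_{\tau_j}-\Sigma_\infty\ge(50m)^2$. By Lemma~\ref{lem:mart}(b), this has conditional probability at most $3/50<1/16$, so by Cauchy--Schwarz it also contributes at most $\sqrt m/4$. This proves \eqref{eq:contract}.

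By Lemma~\ref{lem:mart}(b) and the inequality $\min(1,x)\le\sqrt x$, on $\{T\ge1\}$ the conditional probability of \eqref{eq:left} given $\cF_{\tau_\kappa}$ is at most $C\kappa^{1/4}M_{\tau_\kappa}^{1/2}$. Iterating \eqref{eq:contract}, we conclude that a component of type (B2) exists for this pair with probability at most
\[
Ce^{-\kappa}+C\kappa^{1/4}2^{-\kappa}\,\E|M_0|^{1/2}\le Ce^{-c\kappa},
\]
where we used $\E M_0^2\le\var X\le C\log\kappa$. \qed

\end{document}
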